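# Moderate-Dimensional Central Limit Theorems for the Lasso and Convex M-Estimators

Claude

*Autonomous unpublished manuscript*

## Abstract

When the dimension $p$ is proportional to the sample size $n$, the normalized estimation error, model size and false discovery proportion of the Lasso converge to known constants. The same is true of the analogous summaries in robust and logistic regression. Tests and confidence intervals need the fluctuations around these constants. For quadratic functionals, these have been found for least squares and its linear relatives, but the nonlinear case has remained open.

We prove a central limit theorem, with explicit covariance, for all square-integrable averages of the fitted coefficients and residuals of a convex M-estimator under Gaussian design. The loss may be any finite convex function and the penalty any separable closed convex function. Neither smoothness nor strong convexity is needed, and the averaged function may be discontinuous. We obtain the joint limit law of the error and the numbers of true and false discoveries of the Lasso, the limit law of the error in robust regression, and a replacement for Wilks' theorem in global testing for logistic regression. We also give Lasso-based confidence intervals for the error variance and the signal strength at every ratio $p/n$. The proof combines trace-centered forms in leave-one-out coordinates with an exact change of variables.

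## 1 Introduction

Most estimators for linear regression are defined by convex optimization. Consider the model
$$Y_i=X_i^T\beta_0+\epsilon_i,\qquad i=1,\dots,n, \tag{1.1}$$
where $X=(X_1,\dots,X_n)^T$ has i.i.d. $N(0,1/n)$ entries and $p/n\to\tau\in(0,\infty)$. For a convex loss $\rho$ and a convex penalty $f$, let
$$\hat\beta\in\arg\min_\beta\ \sum_{i=1}^n\rho(Y_i-X_i^T\beta)+\sum_{j=1}^pf(\beta_j). \tag{1.2}$$
Examples are the Lasso, the elastic net, and Huber and quantile regression.

The first-order theory of (1.2) is well developed [4, 13, 12, 26]. It shows that $\|\hat\beta-\beta_0\|^2/n\to\alpha^2$, where $\alpha$ solves a few scalar equations, and it gives the limits of other coordinate averages, such as the fraction of selected variables. We study the next question. What is the limit law of
$$\sqrt n\,\big(\|\hat\beta-\beta_0\|^2/n-\alpha^2\big) \tag{1.3}$$
and of those other averages?

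Guo and Cheng [15] developed such a theory for ordinary least squares (OLS). They express the error of a quadratic functional through linear-quadratic forms, center each form by a trace, and correct the variance for the fluctuations that survive when $\tau>0$. They also point out that the consistency results for general M-estimators do not yield limit distributions. Their own argument conditions on $X$ and uses that OLS is linear in the errors. It therefore does not apply to (1.2), where a statistic such as the model size is not even continuous in the data.

Our main contribution, Theorem 1, is a central limit theorem for (1.2). In suitable leave-one-out coordinates, the linear-quadratic forms of [15] have two nonlinear counterparts, given in (2.7). The variance of any average is the variance suggested by the first-order equations, plus an explicit correction determined by these two forms. The applications are:

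- the error, model size and false discovery proportion of the Lasso (Corollary 1);
- confidence intervals for the error variance and the signal strength (Theorem 2);
- the error of robust regression, including least absolute deviations (Corollary 2);
- the minimum of the objective, and logistic regression (Corollaries 3 and 4).

While [15] uses a martingale argument, our proof uses a change of variables. We compare the law of the solution with a product measure through the area formula, and we evaluate the expected Jacobian exactly. This gives a lower bound on the law of the statistics. The limit of this bound has total mass one, so it is the limit law. No preliminary concentration result is needed.

**Related Works.** Concentration bounds for the Lasso are given in [20, 10], and the limit of its false discovery proportion in [23]. The variance of its model size is bounded in [8]. Estimators of its risk and of the noise level are studied in [3, 6]. These results do not give the limit laws considered here. Asymptotic normality is known for single coordinates and linear contrasts [24, 9], and for the risk of minimum-norm least squares [17].

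The closest recent work is that of Louart [18], who proves a quantitative central limit theorem for linear functionals of regularized M-estimators. That result allows non-Gaussian data, but assumes smoothness, uniform curvature and a quadratic regularizer. To our knowledge, the limit law of (1.3) was not known for the Lasso or for least absolute deviations, and neither was that of the Lasso's model size.

Several ingredients of our proof have earlier sources. Densities of M-estimators were expressed through expected Jacobians in [21, 1], and the Lasso was parametrized jointly with its subgradient in [27]. The Kac–Rice formula was applied to high-dimensional risk minimization, on the exponential scale, in [19, 2]. Kac–Rice integrals are evaluated up to the constant factor for spin glasses in [16, 5].

Section 2 states the main theorem and Section 3 gives the applications. All proofs are in the Appendix. We report no numerical study, but we check the formulas against the cases whose answers are known.

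**Notation.** For convex $F$, let $\operatorname{prox}_F(x)=\arg\min_z\{F(z)+(z-x)^2/2\}$. The $N(0,rI)$ density, in any dimension, is $\varphi_r$. Subscripts $I,J$ select rows and columns. An empty determinant equals one.

## 2 Asymptotic Normality for Convex M-Estimators

To include intercepts and generalized linear models, we allow a fixed number $q\ge0$ of unpenalized regressors $t_i\in\mathbb R^q$, which form the rows of a matrix $T$. We study
$$(\hat\theta,\hat b)\in\arg\min_{\theta,b}\ \sum_{i=1}^n\ell(t_i^T\theta+X_i^Tb,\,e_i)+\sum_{j=1}^pf(\beta_{0j}+b_j),\qquad \hat\beta=\beta_0+\hat b. \tag{2.1}$$
The estimator (1.2) is the case $q=0$, $e_i=\epsilon_i$ and $\ell(z,e)=\rho(e-z)$. A pair is a minimizer if and only if some $\hat r\in\mathbb R^n$ satisfies
$$-\hat r_i\in\partial\ell(t_i^T\hat\theta+X_i^T\hat b,e_i),\qquad (X^T\hat r)_j\in\partial f(\hat\beta_j),\qquad T^T\hat r=0. \tag{2.2}$$
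We call such a triple $(\hat\theta,\hat b,\hat r)$ a solution.

We first recall the first-order equations. Let $(e,t)$ and $\beta_*$ be distributed as $(e_i,t_i)$ and $\beta_{0j}$, and let $g,h$ be standard normal, all four being independent. For $\alpha,\omega,\kappa,\nu>0$ and $\theta_*\in\mathbb R^q$, define
$$
\begin{aligned}
z&=\operatorname{prox}_{\kappa\ell(\cdot,e)}(t^T\theta_*+\alpha g),&\qquad u&=\frac{z-t^T\theta_*-\alpha g}{\kappa\omega},\\
\bar\beta&=\operatorname{prox}_{f/\nu}(\beta_*+\omega h/\nu),& w&=\frac{\bar\beta-\beta_*}{\alpha}.
\end{aligned} \tag{2.3}
$$
Then $u$ is Lipschitz in $g$ and $w$ is Lipschitz in $h$. Primes denote derivatives in these variables. Put
$$c_1=-\nu\alpha/\omega,\qquad c_2=\kappa\omega/\alpha,\qquad\gamma=\kappa\nu=-c_1c_2.$$
The first-order equations are
$$\mathrm Eu^2=1,\qquad \tau\mathrm Ew^2=1,\qquad \mathrm Eu'=c_1,\qquad\tau\mathrm Ew'=c_2,\qquad\mathrm E(tu)=0. \tag{2.4}$$

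**Condition A.**

- **A1.** The entries of $X$ are i.i.d. $N(0,1/n)$, the pairs $(e_i,t_i)\in\mathbb R^{1+q}$ are i.i.d., and the $\beta_{0j}$ are i.i.d. The three families are independent, and the last two laws do not depend on $n$. Also $p=\tau n+o(\sqrt n)$.
- **A2.** The function $\ell$ is Borel, finite, and convex in its first argument. The function $f:\mathbb R\to(-\infty,\infty]$ is closed, proper and convex.
- **A3.** Equations (2.4) have a solution, at which $u$, $w$ and $t$ have finite fourth moments.
- **A4.** At that solution, no nontrivial linear combination of $g$, $u$ and the coordinates of $t$ vanishes almost surely on $\{u'\ne0\}$.

Condition A4 holds automatically in (1.1), with or without an intercept, when $\epsilon$ is not constant. Indeed, $u$ and $u'$ are functions of $\epsilon-\alpha g$, and $g$ is nondegenerate given this variable. So the coefficient of $g$ must vanish. The other coefficients vanish because $u'=0$ almost everywhere on each level set of $u$.

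Given a solution, define
$$\hat g_i=\frac{t_i^T(\hat\theta-\theta_*)+X_i^T\hat b-\kappa\hat r_i}{\alpha},\qquad \hat h_j=\frac{(X^T\hat r)_j+\nu\hat b_j}{\omega}. \tag{2.5}$$
The first is the standardized approximate leave-one-observation-out prediction of [13]. The second is the standardized error of the debiased estimator. By (2.2), substituting them for $g$ and $h$ in (2.3) returns exactly the fitted values, $\hat r_i=\omega u$ and $\hat\beta_j=\bar\beta$.

Let $\psi=(\psi_0,\psi_1,\psi_2)$, where $\psi_0\in\mathbb R^q$, and $\psi_1(g,e,t)$ and $\psi_2(h,\beta_*)$ are square-integrable Borel functions. The statistics of interest are
$$
\mathbb Z_n(\psi)=\frac1{\sqrt n}\sum_{i=1}^n\{\psi_1(\hat g_i,e_i,t_i)-\mathrm E\psi_1\}+\frac1{\sqrt n}\sum_{j=1}^p\{\psi_2(\hat h_j,\beta_{0j})-\mathrm E\psi_2\}+\frac{\sqrt n}{\alpha}\psi_0^T(\hat\theta-\theta_*). \tag{2.6}
$$

Their variance involves
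$$L_1=gu-u',\qquad L_2=hw-w',\qquad a_1=\mathrm Eu'^2,\qquad a_2=\tau\mathrm Ew'^2. \tag{2.7}$$
Summed over coordinates, $L_1$ and $L_2$ are inner products centered by a trace. For OLS, $u$ and $w$ are affine, and these sums are trace-centered linear-quadratic forms of the type used in [15].

For scalars $\mu_1,\mu_2,\lambda_1,\lambda_2$ and $\lambda_0\in\mathbb R^q$, set
$$\tilde\psi_1=\psi_1+\mu_1u^2+\lambda_1u'+\lambda_0^Ttu,\qquad\tilde\psi_2=\psi_2+\mu_2w^2+\lambda_2w'. \tag{2.8}$$
We choose these multipliers to solve the linear equations
$$
\begin{aligned}
\mu_2&=\tfrac12\mathrm E\{(g^2-1)\tilde\psi_1\},&\quad \lambda_2-a_1\lambda_1&=\mathrm E(L_1\tilde\psi_1),&\quad -\psi_0&=\mathrm E(tg\tilde\psi_1),\\
\mu_1&=\tfrac\tau2\mathrm E\{(h^2-1)\tilde\psi_2\},& \lambda_1-a_2\lambda_2&=\tau\mathrm E(L_2\tilde\psi_2).
\end{aligned} \tag{2.9}
$$

**Lemma 1.** *Under Condition A, the system (2.9) has a unique solution.*

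**Theorem 1.** *Assume Condition A.*

*(a) With probability tending to one, (2.2) has exactly one solution.*

*(b) For every $\psi$ as above, $\mathbb Z_n(\psi)\xrightarrow{D}N(0,\zeta^2(\psi))$, where*
$$\zeta^2(\psi)=\operatorname{Var}(\tilde\psi_1)+\tau\operatorname{Var}(\tilde\psi_2)+2\lambda_1\lambda_2-a_1\lambda_1^2-a_2\lambda_2^2. \tag{2.10}$$

*(c) If $\psi_1=0$, then $\zeta^2(\psi)>0$ unless $\psi_0=0$ and $\psi_2$ is almost surely constant.*

Since $\mathbb Z_n$ is linear in $\psi$, any finite collection of these statistics converges jointly.

**Remark 1.** The first two terms of (2.10) are the sandwich variance obtained by formally solving (2.4) with sample averages over independent Gaussian $g_i$ and $h_j$. The last three terms are the variance correction.

**Remark 2.** The proof uses the Gaussian design and the separability of the penalty, and it gives no rate of convergence. Without a penalty, the design covariance and $\beta_0$ may be arbitrary, by invariance. Correlated designs with a penalty and penalized single-index models are not covered.

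## 3 Applications

### 3.1 Error, model size and false discoveries of the Lasso

Take $\rho(x)=x^2/2$ and $f(x)=\lambda|x|$ with $\lambda>0$ fixed. Assume A1, $\mathrm E\epsilon=0$, $\mathrm E\epsilon^2=\sigma^2>0$, $\mathrm E\epsilon^4<\infty$ and $0<\mathrm E\beta_*^2<\infty$. By [4, Section 1], there exist $\varsigma,\nu>0$ such that
$$\varsigma^2=\sigma^2+\tau\mathrm E(\bar\beta-\beta_*)^2,\qquad\nu=1-\tau\mathrm P(\bar\beta\ne0), \tag{3.1}$$
where $\bar\beta$ is $\beta_*+\varsigma h$ soft-thresholded at $\lambda/\nu$. Then $\alpha^2=\varsigma^2-\sigma^2$, $\omega=\nu\varsigma$ and $\kappa=1/\nu-1$ solve (2.4), so Condition A holds. Here
$$u=\frac{\epsilon-\alpha g}{\varsigma},\quad w'=\frac\varsigma\alpha1\{\bar\beta\ne0\},\quad \gamma=1-\nu,\quad a_1=\frac{\alpha^2}{\varsigma^2},\quad a_2=\frac{\gamma\varsigma^2}{\alpha^2}. \tag{3.2}$$

Let $D_0$ and $D_1$ count the selected variables with $\beta_{0j}=0$ and $\beta_{0j}\neq0$, respectively. Put $\gamma_0=\tau\mathrm P(\bar\beta\neq0,\beta_*=0)$.

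**Corollary 1.** *If also $\mathrm P(\beta_*=0)>0$, then*
$$n^{-1/2}\big(\|\hat\beta-\beta_0\|^2-n\alpha^2,\ D_0-n\gamma_0,\ D_1-n(\gamma-\gamma_0)\big)$$
*converges to a nonsingular centered normal law, with covariance determined by (2.10). In particular, the model size $D_0+D_1$ and the false discovery proportion $D_0/(D_0+D_1)$ are asymptotically normal, on the scales $n^{1/2}$ and $n^{-1/2}$.*

### 3.2 Inference for $\sigma^2$ and $\|\beta_0\|^2$

For the Lasso, define
$$\hat\gamma=\frac{\#\{j:\hat\beta_j\neq0\}}n,\qquad \tilde r=\frac{Y-X\hat\beta}{1-\hat\gamma},\qquad \hat\varsigma^2=\frac{\|\tilde r\|^2}n,\qquad\hat\beta^d=\hat\beta+X^T\tilde r.$$
The bias-corrected estimators of $\sigma^2$ and of the signal strength $Q_n=\|\beta_0\|^2/n$ are
$$\hat\sigma^2=\Big(1+\frac pn-2\hat\gamma\Big)\hat\varsigma^2-\frac{\|X^T\tilde r\|^2}n,\qquad\hat Q=\frac{\|\hat\beta^d\|^2}n-\frac pn\hat\varsigma^2.$$
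The first was proposed and shown to be consistent in [3]. The second is the Lasso analogue of the estimator in [15]. We estimate their variances by
$$
\begin{aligned}
\hat\zeta_\sigma^2&=\frac1n\sum_i\tilde r_i^4-3\hat\varsigma^4+2\Big(\frac pn-\hat\gamma\Big)\hat\varsigma^4+\frac{2\hat\sigma^4+2\{(1-\hat\gamma)\hat\varsigma^2-\hat\sigma^2\}^2}{1-\hat\gamma},\\
\hat\zeta_Q^2&=4\hat\varsigma^2\hat Q+\frac{2p}n\hat\varsigma^4+\frac{4(\hat\beta^T\hat\beta^d/n-\hat Q)^2}{1-\hat\gamma}.
\end{aligned}
$$

**Theorem 2.** *In the setting of Section 3.1, suppose that $\mathrm E\epsilon^8+\mathrm E\beta_*^4<\infty$. For every $\tau>0$ and $\lambda>0$,*
$$\frac{\sqrt n(\hat\sigma^2-\sigma^2)}{\hat\zeta_\sigma}\xrightarrow{D}N(0,1),\qquad\frac{\sqrt n(\hat Q-Q_n)}{\hat\zeta_Q}\xrightarrow{D}N(0,1).$$

**Remark 3.** The OLS values are $\gamma=\tau<1$ and $\varsigma^2=\sigma^2/(1-\tau)$. With $Q=\tau\mathrm E\beta_*^2$, the two limiting variances then become
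$$\mathrm E\epsilon^4+\sigma^4\frac{3\tau-1}{1-\tau}\qquad\text{and}\qquad\frac{4\sigma^2Q}{1-\tau}+\frac{2\sigma^4\tau(1+\tau)}{(1-\tau)^3}.$$
These agree with Proposition 1 and Remark 3 of [15]. At the other extreme, $\hat\beta=0$ and Gaussian errors give the variances of Dicker's moment estimators [11].

### 3.3 Robust regression

Let $f=0$ and $\tau<1$. Let the rows of the design be i.i.d. $N(0,\Sigma)$, for any nonsingular $\Sigma$, and write $\|b\|_\Sigma^2=b^T\Sigma b$. Then (2.4) reduces to the two equations of [13], whose solvability is studied in [12, 7]. Put
$$A=\mathrm E(u^2u')+\tau^{-1/2},\qquad B=1-\mathrm E(guu'),\qquad D=B^2-A\,\mathrm E\{(g^2-1)u'\}.$$

**Corollary 2.** *Let $\rho$ be finite and convex and $p=\tau n+o(\sqrt n)$. Let the errors be i.i.d., nonconstant and independent of the design, and assume A3. Then $D>0$ and, for every $\beta_0$,*
$$\sqrt n\left(\frac{\|\hat\beta-\beta_0\|_\Sigma^2}{\alpha^2}-1\right)\xrightarrow{D}N\left(0,\ \frac{\operatorname{Var}(Bu^2+2Au')+4(1-a_1)A^2-2B^2/\tau}{D^2}\right).$$
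*The variance is positive.*

For Lipschitz $\rho$, the variable $u$ is bounded, so the errors need no moments. For OLS with Gaussian errors the variance equals $2/\{\tau(1-\tau)\}$, in agreement with the exact law $\sigma^2\chi^2_p/\chi^2_{n-p+1}$.

### 3.4 The minimum value and logistic regression

Define
$$M_1=\ell(z,e)+\tfrac12\kappa\omega^2u^2,\qquad M_2=f(\bar\beta)+\tfrac12\nu\alpha^2w^2-\alpha\omega hw.$$

**Corollary 3.** *Assume Condition A, and let $\ell(z,e)$ and $f(\bar\beta)$ be square-integrable. The minimum $V_n$ of (2.1) satisfies*
$$\frac{V_n-n\mathrm E\ell(z,e)-p\,\mathrm Ef(\bar\beta)}{\sqrt n}\xrightarrow{D}N\big(0,\ \operatorname{Var}M_1+\tau\operatorname{Var}M_2-\alpha^2\omega^2\big).$$

Now consider logistic regression with labels $Y_i=\pm1$, rows $X_i\sim N(0,\Sigma)$, $p=\tau n+o(\sqrt n)$, and $\beta_0^T\Sigma\beta_0$ fixed. If $\beta_0\ne0$, write the maximum likelihood estimator as $\hat\theta\beta_0+\hat\beta^\perp$, where $\hat\beta^\perp$ is $\Sigma$-orthogonal to $\beta_0$. Take
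$$t_i=X_i^T\beta_0,\qquad e_i=Y_i,\qquad \ell(z,e)=\log(1+\exp(-ez)),\qquad f=0.$$
Then (2.4) is the system of Sur and Candès [24]. If $\beta_0=0$, take $q=0$. This gives the system of [25], which is solvable for $\tau<1/2$.

**Corollary 4.** *Suppose that (2.4) has a solution.*

*(a) If $\beta_0\ne0$, then $\sqrt n\,\big(\hat\theta-\theta_*,\ \|\hat\beta^\perp\|_\Sigma^2-\alpha^2,\ V_n/n-\mathrm E\ell(z,e)\big)$ has a centered normal limit, with covariance determined by (2.10).*

*(b) If $\beta_0=0$, the likelihood ratio statistic $\mathrm{LR}=2(n\log2-V_n)$ satisfies*
$$\frac{\mathrm{LR}-2n\{\log2-\mathrm E\ell(z,e)\}}{\sqrt{n(4\operatorname{Var}M_1-2\alpha^2\omega^2)}}\xrightarrow{D}N(0,1).$$

The constants in (b) depend only on $\tau$, so (b) gives a test of all $p$ coefficients. The rescaled chi-square limits of [24, 25] concern a fixed number of coefficients.

## Appendix

### A.1 The reference law and preliminary lemmas

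Put $v=g+c_2u$ and $s=h+c_1w$. Proximal maps are nondecreasing and 1-Lipschitz, so $-c_2u'=1-v'$ and $-c_1w'=1-s'$ lie in $[0,1]$. Since $\ell$ is finite, $v$ maps $\mathbb R$ onto $\mathbb R$. Since $u$ is monotone and $\mathrm Eu^2=1$, we also have:

(H) With positive probability over $(e,t)$, there is a half-line of values of $g$ on which $|u|$ is bounded away from zero and $v$ is unbounded.

In particular, $\mathrm E(v'u^2)>0$.

Under the *reference law* $\mathrm P_0$, the rows $(g_i,e_i,t_i,\xi_i)$ and columns $(h_j,\beta_{0j},\eta_j)$ are all independent and follow the scalar model of Section 2. Given the other variables, $\xi_i$ and $\eta_j$ are Bernoulli with parameters $-c_2u_i'$ and $-c_1w_j'$. Thus $\mathrm E\xi=\tau\mathrm E\eta=\gamma$, and $\xi$ is not constant. Define
$$d_1=-\xi/c_2,\qquad d_2=-\eta/c_1,\qquad L_1^*=gu-d_1,\qquad L_2^*=hw-d_2.$$
The conditional means of $d_1,d_2$ are $u',w'$, and
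$$a_1^*:=\mathrm Ed_1^2=-c_1/c_2,\qquad a_2^*:=\tau\mathrm Ed_2^2=1/a_1^*.$$

We use the following functions:

- row functions: $\psi_1$, $\xi$, and all products of two coordinates of $(g,u,t)$, with or without a factor $\xi$;
- column functions: $\psi_2$, $\eta$, and all products of two coordinates of $(h,w)$, with or without a factor $\eta$.

Let $\mathcal H$ be the direct sum of their two spans, modulo constants, with $\|\chi\|^2=\operatorname{Var}\chi_1+\tau\operatorname{Var}\chi_2$. For $Z\in\mathcal H$, write $Z(\chi)=\langle Z,\chi\rangle$. A configuration of rows and columns defines $Z_n\in\mathcal H$ by
$$Z_n(\chi)=n^{-1/2}\sum_i(\chi_{1i}-\mathrm E\chi_1)+n^{-1/2}\sum_j(\chi_{2j}-\mathrm E\chi_2).$$

For row functions $\chi$ that are absolutely continuous in $g$, have polynomial growth together with their derivatives, and do not involve $\xi$, Gaussian integration by parts gives
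$$\mathrm E\{(g^2-1)\chi\}=\mathrm E(g\chi'),\qquad\mathrm E(L_1^*\chi)=\mathrm E(u\chi'),\qquad\mathrm E(tg\chi)=\mathrm E(t\chi').$$
The same holds for columns. These identities and (2.4) yield
$$\|L_l^*\|^2=1+a_l^*,\quad\langle L_1^*,g^2/2\rangle=c_1,\quad\langle L_2^*,h^2/2\rangle=c_2,\quad\langle L_1^*,tg\rangle=\langle g^2,tg\rangle=0. \tag{A.1}$$

For $\vartheta=(x_1,y_1,x_2,y_2,\phi)\in\mathbb R^{4+q}$, define
$$U\vartheta=\big(x_2g^2/2+y_2L_1^*+\phi^Ttg,\ \ x_1h^2/2+y_1L_2^*\big)\in\mathcal H.$$
Given $Z^0\in\mathcal H$, put $Z=Z^0+U\vartheta$ and consider the following equations for $\vartheta$:
$$Z(u^2)=x_1,\quad Z(w^2)=x_2,\quad Z(d_1)=y_1-a_1^*y_2,\quad Z(d_2)=y_2-a_2^*y_1,\quad Z(tu)=0. \tag{A.2}$$

**Proof of Lemma 1.** We first show that (A.2) is nonsingular. With $\Gamma=x_2g/2+y_2u+t^T\phi$, its row equations read
$$x_1=Z^0(u^2)+2\mathrm E(u'u\Gamma),\quad y_1=Z^0(d_1)+\mathrm E(u'g\Gamma)-\tfrac12c_1x_2,\quad0=Z^0(tu)+\mathrm E(u't\Gamma).$$
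The column equations are analogous, without $t$. Let $\dot g,\dot u$ be the residuals of $g,u$ after least squares regression on $t$ with weight $|u'|$. Set
$$
\begin{aligned}
A_1&=\mathrm E(u'\dot u^2),&B_1&=\mathrm E(u'\dot g\dot u),&C_1&=\mathrm E(u'\dot g^2)-c_1,\\
A_2&=\tau\mathrm E(w'w^2),&B_2&=\tau\mathrm E(w'hw),&C_2&=\tau\mathrm E(w'h^2)-c_2,
\end{aligned}
\qquad N_l=\begin{pmatrix}B_l&2A_l\\C_l/2&B_l\end{pmatrix}.
$$
After eliminating $\phi$, the homogeneous equations are $(x_1,y_1)^T=N_1(x_2,y_2)^T$ and $(x_2,y_2)^T=N_2(x_1,y_1)^T$. Up to sign, the determinant of (A.2) is therefore
$$\mathcal D=\det\mathrm E(|u'|tt^T)\cdot\det(I-N_1N_2).$$

By A4, the first factor is positive and $A_1<0$. Also $A_2>0$, because $\mathrm Ew'>0$ and $w'=0$ almost everywhere on $\{w=0\}$. Direct expansion gives
$$\det(I-N_1N_2)=\Lambda_0+\Lambda_1\Lambda_2, \tag{A.3}$$
where
$$\Lambda_0=-\frac{(A_1B_2+A_2B_1)^2}{A_1A_2}\ge0,\qquad\Lambda_1=1+\frac{A_2}{A_1}\det N_1,\qquad\Lambda_2=1+\frac{A_1}{A_2}\det N_2.$$
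Define
$$
\begin{aligned}
m_1&=\mathrm E(\xi\dot u^2)=-c_2A_1,&R_1&=\min_x\mathrm E\{\xi(\dot g-x\dot u)^2\}=-c_2(C_1+c_1-B_1^2/A_1),\\
m_2&=\tau\mathrm E(\eta w^2)=-c_1A_2,&R_2&=\min_x\tau\mathrm E\{\eta(h-xw)^2\}=-c_1(C_2+c_2-B_2^2/A_2).
\end{aligned}
$$
Substitution shows that
$$\gamma\Lambda_1=m_2R_1+\gamma(1-m_2),\qquad\gamma\Lambda_2=m_1R_2+\gamma(1-m_1). \tag{A.4}$$
We have $0<m_2\le1$, and $R_1>0$ by A4. Moreover, $m_1\le1-\mathrm E(v'u^2)<1$. Hence $\Lambda_1,\Lambda_2>0$ and $\mathcal D>0$.

Let $\psi^*$ be (2.8) with $d_1,d_2$ in place of $u',w'$. Conditioning on the variables other than $\xi,\eta$ gives
$$\langle L_l^*,\psi^*\rangle=\langle L_l,\tilde\psi\rangle-\lambda_l(a_l^*-a_l),\qquad\|\psi^*\|^2=\|\tilde\psi\|^2+\sum_{l=1}^2\lambda_l^2(a_l^*-a_l). \tag{A.5}$$
Thus (2.9) states that, for every $\vartheta$,
$$\langle U\vartheta,\psi^*\rangle+\psi_0^T\phi=\mu_1x_1+\mu_2x_2+\lambda_1(y_1-a_1^*y_2)+\lambda_2(y_2-a_2^*y_1). \tag{A.6}$$
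As a system for the multipliers, (A.6) has the transposed matrix of (A.2), so it is nonsingular. ∎

For linearly independent linear forms $\mathcal L=(\mathcal L_1,\dots,\mathcal L_k)$, let $\delta(\mathcal L)\,dZ$ be the limit of $\varphi_\varepsilon(\mathcal L)\,dZ$ as $\varepsilon\to0$. It is a multiple of Lebesgue measure on $\ker\mathcal L$. Replacing $\mathcal L$ by $M\mathcal L$ divides it by $|\det M|$. From now on,
$$\mathcal L(Z)=\big(Z(uv)-Z(ws),\ Z(tu),\ Z(\xi)-Z(\eta)\big).$$
These forms are the normalized, centered versions of
$$S=(u^Tv-w^Ts,\ T^Tu),\qquad K=\sum_i\xi_i-\sum_j\eta_j,$$
where $u,v,w,s$ also denote the vectors of row and column values.

**Lemma A.1.** *The forms $\mathcal L$ are linearly independent. There are events $G_n$, not involving $\xi,\eta$, on which $S$ has a bounded density, and which have the following property. Let $\mathcal C_n$ be the event that each row and each column lies in a prescribed set of probability at least $1-n^{-2}$. For every bounded continuous $\Phi$,*
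$$n^{q/2+1}\,\frac{\mathrm E_0\{\Phi(Z_n);\ G_n\cap\mathcal C_n,\ K=q,\ S\in dx\}}{dx}\longrightarrow\int\Phi(Z)\,\delta(\mathcal L(Z))\,\varphi_1(Z)\,dZ,$$
*uniformly over almost all $\|x\|\le1$.*

**Proof.** We adapt the classical Fourier proof of local limit theorems [22]. Let $\mathsf S=(uv,tu)$. Suppose that $u(x_0v+x^Tt)$ is almost surely constant in $g$. Then $x_0=0$ by (H), and $x=0$ by A4. Hence the derivatives $\mathsf S'$ of $q+1$ independent rows are linearly independent with positive probability. By the area formula, the law of the sum of $q+1$ copies of $\mathsf S$ has a nonzero absolutely continuous part.

Consequently no nontrivial linear combination of the coordinates of $\mathsf S$ is countably valued. Since $\xi$ is not constant, $(\mathsf S,\xi)$ has a nonsingular covariance, which proves the first claim. For the same reasons, its characteristic function has modulus less than one on $\mathbb R^{q+1}\times[-\pi,\pi]$, except at the origin.

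Group the rows into $N=\lfloor n/(q+1)\rfloor$ blocks of size $q+1$. Choose a Borel set on which the law of a block sum of $\mathsf S$ has bounded density and mass $\pi_0\in(0,1)$. Let $G_n$ be the event that at least two block sums fall in this set. Then $S$ has a bounded density on $G_n$, and $\mathrm P_0(G_n^c)$ is exponentially small.

Fix $\chi\in\mathcal H$ and consider
$$\Psi_n(k,k_0)=\mathrm E_0\big[\exp\{ik^TS+ik_0(K-q)+iZ_n(\chi)\};\ G_n\cap\mathcal C_n\big].$$
Split the factor of one block as $f_1+f_2$, according to whether its sum falls in the chosen set. We have $|f_2|\le1-\pi_0$, and $\int|f_1|^2dk\le C$ by Plancherel's theorem. The terms involving $\chi$ and $\mathcal C_n$ change $f_1$ by $o(1)$ uniformly. So the Riemann–Lebesgue lemma gives $|f_1|\le\pi_0/2$ for $\|k\|\ge R$, if $R$ and $n$ are large. In that region,
$$|\Psi_n|\le N^2|f_1|^2(1-\pi_0/2)^{N-2},$$
whose integral is exponentially small.

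For $\|k\|\le R$, we may drop $G_n$ at an exponentially small cost, after which $\Psi_n$ factorizes. Each row factor has modulus at most $\exp\{-c(\|k\|^2+k_0^2)+C/n\}$. This follows from Taylor expansion near the origin and from compactness elsewhere. Each column factor has modulus at most one.

By A1 and (2.4), $\mathrm E_0S$ and $\mathrm E_0K$ are $o(\sqrt n)$. Apply Fourier inversion and rescale $(k,k_0)$ by $n^{-1/2}$. The ordinary central limit theorem and dominated convergence give the assertion for $\Phi(Z)=\exp\{iZ(\chi)\}$. Lévy's continuity theorem, applied along any sequence of levels $x$ outside a null set, extends it to all bounded continuous $\Phi$. ∎

For $(Z,\phi)\in\mathcal H\times\mathbb R^q$, write $x_1=Z(u^2)$, $x_2=Z(w^2)$, $z_1=Z(gu)-c_1x_2$ and $z_2=Z(hw)-c_2x_1$. Note that $z_1-z_2=Z(uv)-Z(ws)$. Define $W=2\pi\sqrt\gamma\,\mathcal D\exp(\mathcal E)$, where
$$\mathcal E=\frac{x_2Z(g^2)+x_1Z(h^2)}2-\frac{x_2^2+\tau x_1^2}4+\phi^TZ(tg)-\frac{\mathrm E(t^T\phi)^2}2+\frac{z_1^2}2+\frac{Z(\eta)^2}{2\gamma}.$$

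**Lemma A.2.** *The measure*
$$\Pi=W(Z,\phi)\,\delta(\mathcal L(Z))\,\varphi_1(Z)\,dZ\,d\phi$$
*is a centered Gaussian probability measure with support $\ker\mathcal L\times\mathbb R^q$. Under $\Pi$, the variable $Z(\psi_1,\psi_2)+\psi_0^T\phi$ has variance (2.10).*

**Proof.** Let $Z^0$ be standard Gaussian on the orthogonal complement of $L_1^*,L_2^*$ in $\mathcal H$. Let $\vartheta$ solve (A.2), with $Z=Z^0+U\vartheta$. We show that $(Z,\phi)$ has law $\Pi$.

By (A.1), the law of $(Z^0,\vartheta)$ is
$$2\pi\sqrt{(1+a_1^*)(1+a_2^*)}\ \mathcal D\ \delta\big(\text{(A.2)},\,Z^0(L_1^*),\,Z^0(L_2^*)\big)\,\varphi_1(Z^0)\,dZ^0\,d\vartheta,$$
where (A.2) stands for the differences of the two sides of its equations. The change of variables $(Z^0,\vartheta)\mapsto(Z,\vartheta)$ has determinant one. Modulo the equations (A.2), the identities (A.1) give
$$Z^0(L_1^*)=z_1-y_1-y_2,\qquad Z^0(L_2^*)=z_2-y_1-y_2.$$
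Replace the second of these forms by the difference $z_1-z_2$. Also add $a_2^*$ times the third equation of (A.2) to the fourth, which becomes $\{Z(\xi)-Z(\eta)\}/c_1=0$.

Integrate out $x_1,x_2$ with the first two equations. Integrate out $y_1,y_2$ with the third equation and $y_1+y_2=z_1$, a pair whose determinant is $1+a_1^*$. What remains is $\delta(\mathcal L(Z))\varphi_1(Z^0)\,dZ\,d\phi$, multiplied by
$$2\pi\mathcal D\,|c_1|\sqrt{(1+a_2^*)/(1+a_1^*)}=2\pi\sqrt\gamma\,\mathcal D.$$

Next, $\log\{\varphi_1(Z^0)/\varphi_1(Z)\}=\langle Z,U\vartheta\rangle-\|U\vartheta\|^2/2$. The terms free of $y_1,y_2$ are the first four terms of $\mathcal E$. Since $Z^0(L_l^*)=0$ and $a_1^*a_2^*=1$, the other terms add up to
$$\frac{(1+a_1^*)y_2^2+(1+a_2^*)y_1^2}2=\frac{(y_1+y_2)^2-Z(d_1)Z(d_2)}2=\frac{z_1^2}2+\frac{Z(\eta)^2}{2\gamma}.$$
So $(Z,\phi)$ has law $\Pi$.

Finally, (A.2) and (A.6) give $Z(\psi_1,\psi_2)+\psi_0^T\phi=Z^0(\psi^*)$. Its variance is
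$$\|\psi^*\|^2-\frac{(\lambda_2-a_1^*\lambda_1)^2}{1+a_1^*}-\frac{(\lambda_1-a_2^*\lambda_2)^2}{1+a_2^*}=\|\psi^*\|^2+2\lambda_1\lambda_2-a_1^*\lambda_1^2-a_2^*\lambda_2^2.$$
By (A.5), this equals (2.10). ∎

### A.2 Proof of Theorem 1

We use the area formula [14, Section 3.3] in the following form. If $F:\mathbb R^d\to\mathbb R^d$ is Lipschitz, $\mathcal B$ is Borel and $k\ge0$ is Borel, then
$$\int_{\mathcal B}k(F(x))\,|\det\nabla F(x)|\,dx=\int k(y)\,\#\{x\in\mathcal B:F(x)=y\}\,dy.$$

**Step 1: counting solutions.** Given the data, define the Lipschitz map
$$F(g,h,\phi)=\big(v-Xw-n^{-1/2}T\phi,\ \ s-X^Tu,\ \ -T^Tu\big)$$
on $\mathbb R^{n+p+q}$. Its zeros correspond one-to-one to the solutions of (2.2), through (2.5) and $\phi=\sqrt n(\hat\theta-\theta_*)/\alpha$.

Every fiber $F^{-1}(y)$ is convex. Indeed, $F=y$ is the optimality system of (2.1) after shifting the arguments of $\ell$ and adding a linear function of $(\theta,b)$. The primal-dual solutions of that convex problem form a convex set, and $(g,h,\phi)$ is an affine function of them. A point where $F$ has a nonsingular derivative is isolated in its fiber, so it is the only point of that fiber.

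By Lusin's theorem, there are compact sets of values of $(g,e,t)$ and of $(h,\beta_*)$, each of probability at least $1-n^{-2}$, on which $u',w'$ exist and $u,w,u',w',\psi_1,\psi_2$ are continuous. We choose them to avoid the null set where a linear relation among the functions spanning $\mathcal H$ fails. Let $\mathcal C_n$ be the event that all rows and columns lie in these sets.

Fix a bounded open set $\mathcal O$, and put
$$\mathsf T_n=\big(Z_n(\psi_1,\psi_2),\,Z_n(u^2),\,Z_n(w^2),\,\phi\big).$$
Let $\mathcal A$ be the compact set of configurations in $\mathcal C_n$ with $\mathsf T_n\in\overline{\mathcal O}$. Let $P_n$ be the probability that $F$ has a unique zero and that $\mathsf T_n\in\overline{\mathcal O}$ there.

Write $M=\nabla F$. For $\delta>0$, let $\mathcal B$ be the set of $(g,h,\phi)$ for which the configuration lies in $\mathcal A$ and $|\det M|\ge\delta$. It is compact, and $F$ is injective on it. By the area formula, $\int_{\mathcal B}|\det M|\varphi_\varepsilon(F)\le1$. This integral tends to zero as $\varepsilon\to0$ unless $0\in F(\mathcal B)$. The reverse Fatou lemma and the inequality $|x|1\{|x|\ge\delta\}\ge x-\delta$ give
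$$P_n\ge\limsup_{\varepsilon\to0}\ \mathrm E\int_{\mathcal A\cap G_n}(\det M-\delta)\,\varphi_\varepsilon(F)\,dg\,dh\,d\phi. \tag{A.7}$$

**Step 2: expanding the Jacobian.** The column of $M$ belonging to $g_i$ is affine in $-c_2u_i'$, and the column belonging to $h_j$ is affine in $-c_1w_j'$. By multilinearity, $\det M$ is the expectation over $\xi,\eta$ of the determinant $\Delta$ in which these numbers are replaced by $\xi_i$ and $\eta_j$.

Let $I=\{i:\xi_i=1\}$, $J=\{j:\eta_j=1\}$ and $k=|J|$. After the replacement, the columns indexed by $i\notin I$ and $j\notin J$ are unit vectors. Removing them and rescaling the others leaves $\left(\begin{smallmatrix}0&-C\\C^T&0\end{smallmatrix}\right)$, where $C=[X_{IJ},T_I]$. Therefore
$$\Delta=1\{K=q\}\,n^{-q/2}c_2^{-q}\gamma^{-k}\,\det[X_{IJ},T_I]^2\ \ge0. \tag{A.8}$$

**Step 3: integrating over $X$.** Put $r_1=\|u\|^2/n$, $r_2=\|w\|^2/n$ and $\tilde v=v-n^{-1/2}T\phi$. On $\mathcal A$, we have $r_1,r_2=1+O(n^{-1/2})$.

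The vector $Xw$ is $N(0,r_2I)$. Given $Xw$, the component of $X^Tu$ along $w$ is determined, and the orthogonal component is Gaussian with variance $r_1$. So $(Xw,X^Tu)$ has law $\bar p(a,b)\,\delta(u^Ta-w^Tb)\,da\,db$, where
$$\bar p(a,b)=\sqrt{2\pi nr_1r_2}\ \varphi_{r_2}(a)\,\varphi_{r_1}(b)\,\exp\Big\{\frac{(u^Ta)^2}{2nr_1r_2}\Big\}.$$
Split the first $n+p$ coordinates of $F$ into a component in the hyperplane $\{u^Ta=w^Tb\}$ and a normal component. The first is a nondegenerate Gaussian vector. The second is the constant $(u^T\tilde v-w^Ts)/\sqrt{n(r_1+r_2)}$. Hence, for fixed $n$ and uniformly on $\mathcal A$ as $\varepsilon\to0$,
$$\frac{\mathrm E_X\{\Delta\,\varphi_\varepsilon(F)\}}{\varphi_1(g)\varphi_1(h)}=\{W_n+o(1)\}\ \varphi_{\varepsilon n(r_1+r_2)}(u^T\tilde v-w^Ts)\ \varphi_\varepsilon(T^Tu). \tag{A.9}$$
Here $W_n\ge0$ is continuous on $\mathcal A$ for each $\xi,\eta$, and on $\{S=0\}$ it equals
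$$W_n=\frac{\bar p(\tilde v,s)}{\varphi_1(g)\varphi_1(h)}\ \mathrm E_X(\Delta\mid Xw=\tilde v,\ X^Tu=s).$$
The same expansion holds with $1$ in place of $\Delta$.

We now evaluate $W_n$ as $n\to\infty$. All estimates are uniform over $S=0$, $K=q$ and bounded $(Z_n,\phi)$. Let $m=u^Tv=w^Ts$. Substituting $v=g+c_2u$ and $s=h+c_1w$, and completing the square, gives
$$\bar p(\tilde v,s)=\sqrt{2\pi nr_1r_2}\ \varphi_{r_2}(g-n^{-1/2}T\phi)\,\varphi_{r_1}(h)\,\exp\Big\{n\gamma+\frac{(m-nc_2r_1-nc_1r_2)^2}{2nr_1r_2}\Big\}. \tag{A.10}$$
Here $r_l=1+\{x_l+o(1)\}/\sqrt n$ and $m-nc_2r_1-nc_1r_2=\sqrt n\{z_1+o(1)\}$, with $x_l,z_1$ evaluated at $Z_n$. A second-order Taylor expansion yields
$$\frac{\bar p(\tilde v,s)}{\varphi_1(g)\varphi_1(h)}=\{1+o(1)\}\sqrt{2\pi n}\,\exp\Big\{n\gamma+\mathcal E(Z_n,\phi)-\frac{Z_n(\eta)^2}{2\gamma}\Big\}. \tag{A.11}$$

Conditionally on $Xw=\tilde v$ and $X^Tu=s$, the matrix $X$ has the law of
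$$\frac{\tilde vw^T}{nr_2}+\frac{us^T}{nr_1}-\frac{m\,uw^T}{n^2r_1r_2}+P_u^\perp X'P_w^\perp,$$
where $X'$ is an unconditioned copy and $P_u^\perp,P_w^\perp$ project orthogonally to $u,w$. Let the $k$ columns of $O$ be an orthonormal basis of the orthogonal complement of the columns of $T_I$. Then
$$\det[X_{IJ},T_I]^2=\det(T_I^TT_I)\,\det(O^TX_{IJ})^2.$$
In orthonormal bases whose first vectors are proportional to $O^Tu_I$ and $w_J$, the matrix $O^TX_{IJ}$ has independent Gaussian entries. Write it as
$$\begin{pmatrix}b_0&b_2^T\\b_1&H\end{pmatrix}.$$
The block $H$ has i.i.d. $N(0,1/n)$ entries. The determinant is $b_0\det H-b_2^T\operatorname{adj}(H)b_1$.

We have $\mathrm E(\det H)^2=(k-1)!/n^{k-1}$. Distinct cofactors of $H$ are uncorrelated, and each has second moment $(k-2)!/n^{k-2}$. The cross term vanishes under $H\mapsto-H$. Thus
$$\mathrm E\det(O^TX_{IJ})^2=\frac{k!}{n^k}\Big\{\frac nk\,\mathrm Eb_0^2+\frac{n^2}{k(k-1)}\,\mathrm E\|b_1\|^2\,\mathrm E\|b_2\|^2\Big\}. \tag{A.12}$$

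Since $Z_n$ is bounded, all empirical moments spanning $\mathcal H$ converge to their means. In particular, $k/n\to\gamma$, $m/n\to c_1+c_2$, and
$$
\begin{aligned}
\|O^Tu_I\|^2/n&\to m_1,& u_I^TOO^Tv_I/n&\to c_2(m_1-B_1),\\
\|w_J\|^2/n&\to m_2,& w_J^Ts_J/n&\to c_1(m_2-B_2).
\end{aligned}
$$
The variance of $b_0$ is at most $1/n$, and its mean tends to
$$\frac{c_2(m_1-B_1)m_2+c_1(m_2-B_2)m_1-(c_1+c_2)m_1m_2}{\sqrt{m_1m_2}}=\frac{c_1c_2(A_1B_2+A_2B_1)}{\sqrt{m_1m_2}}.$$
Hence $\mathrm Eb_0^2\to\gamma\Lambda_0$.

The mean of $b_1$ is $\|w_J\|/(nr_2)$ times the component of $O^Tv_I$ orthogonal to $O^Tu_I$. Its squared norm tends to $m_2R_1$. Each entry of $b_1$ has variance $\{1-m_2+o(1)\}/n$. By (A.4), $\mathrm E\|b_1\|^2\to\gamma\Lambda_1$, and in the same way $\mathrm E\|b_2\|^2\to\gamma\Lambda_2$. By (A.3), the expression in braces in (A.12) tends to $\det(I-N_1N_2)$.

Finally, $\det(T_I^TT_I)\sim(nc_2)^q\det\mathrm E(|u'|tt^T)$. Since $k=n\gamma+\sqrt n\{Z_n(\eta)+o(1)\}$, Stirling's formula gives
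$$\frac{k!\,\exp(n\gamma)}{(n\gamma)^k}=\{1+o(1)\}\sqrt{2\pi n\gamma}\,\exp\Big\{\frac{Z_n(\eta)^2}{2\gamma}\Big\}.$$
Combining these estimates with (A.8), (A.11) and (A.12), we obtain
$$W_n=\{1+o(1)\}\,n^{q/2+1}\,W(Z_n,\phi). \tag{A.13}$$

**Step 4: passing to the limit.** The division by $\varphi_1(g)\varphi_1(h)$ in (A.9) turns (A.7) into an integral against $\mathrm P_0\otimes d\phi$.

For fixed $\phi$, the vector $(u^T\tilde v-w^Ts,\,T^Tu)$ is the image of $S$ under a linear map of determinant one. Replace $r_1+r_2$ by its minimum or its maximum over $\mathcal A$. This bounds the kernel in (A.9) below or above by $1+O(n^{-1/2})$ times an approximate identity in $S$. Since $S$ has a bounded density on $G_n$, the error term in (A.9) disappears as $\varepsilon\to0$. The term involving $\delta$ in (A.7) then disappears as $\delta\to0$.

Let $0\le\Phi\le1$ be continuous, with compact support in the set of $(Z,\phi)$ whose image $\mathsf T$ lies in $\mathcal O$. Since the remaining integrand is nonnegative, we may multiply it by $\Phi(Z_n,\phi)$. By continuity and compactness, (A.13) remains valid on the support of $\Phi$ when $K=q$ and $\|S\|$ is below some positive number depending on $n$. Let $\varepsilon\to0$ and then $n\to\infty$. Lemma A.1, with Fatou's lemma in $\phi$, gives
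$$\liminf_nP_n\ge\int\Phi\,W\,\delta(\mathcal L(Z))\,\varphi_1(Z)\,dZ\,d\phi=\int\Phi\,d\Pi.$$
Taking the supremum over $\Phi$ yields $\liminf_nP_n\ge\Pi(\mathsf T\in\mathcal O)$.

By Lemma A.2, $\Pi$ has mass one. Letting $\mathcal O$ increase to the whole space proves (a). Every open set is an increasing union of bounded open sets whose closures it contains. The portmanteau theorem therefore shows that $\mathsf T_n$, evaluated at the solution, converges to its law under $\Pi$. Lemma A.2 gives (b).

Since $\Pi$ has support $\ker\mathcal L\times\mathbb R^q$, we have $\zeta^2(\psi)=0$ exactly when
$$\psi_0=0\quad\text{and}\quad(\psi_1,\psi_2)\in\operatorname{span}\{(uv,-ws),\,(tu,0),\,(\xi,-\eta)\}\ \text{ in }\mathcal H. \tag{A.14}$$
The covariance of $(uv,tu,\xi)$ is nonsingular, so $\psi_1=0$ forces all coefficients to vanish. This proves (c). ∎

### A.3 Proofs for Section 3

**Proof of Corollary 1.** Apply Theorem 1 with $\psi_1=0$ and $\psi_2$ a linear combination of
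$$\alpha^2w^2,\qquad 1\{\bar\beta\ne0,\beta_*=0\},\qquad 1\{\bar\beta\ne0,\beta_*\ne0\}.$$
The first function is not countably valued. The other two are indicators of disjoint events of positive probability, whose union has probability less than one. So the three functions are linearly independent modulo constants, and part (c) gives nonsingularity. The delta method gives the last assertion. ∎

**Proof of Theorem 2.** Put $\hat\nu=1-\hat\gamma$, $\hat\kappa=1/\hat\nu-1$, $\hat\alpha^2=\|\hat b\|^2/n$ and $\hat\omega^2=\|\hat r\|^2/n$. These are root-$n$ consistent by Theorem 1. We have the exact identities
$$
\begin{aligned}
\hat\sigma^2-\sigma^2&=\frac1n\sum_i(\tilde r_i^2-\sigma^2-\hat\alpha^2)-\frac1n\sum_j\big[(X^T\tilde r)_j^2+\hat\varsigma^2(2\cdot1\{\hat\beta_j\neq0\}-1)-\hat b_j^2\big],\\
\hat Q-Q_n&=\frac1n\sum_j\big\{(\hat\beta_j^d)^2-\beta_{0j}^2-\hat\varsigma^2\big\}.
\end{aligned}
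$$
Write $\tilde r=(1+\hat\kappa)\hat r$ in the row sum. Write $\tilde r=\hat r/\hat\nu$ and $\hat\varsigma=\hat\omega/\hat\nu$ in the column sums. Each summand is then a finite combination of fixed square-integrable functions, with coefficients smooth in $(\hat\alpha,\hat\kappa,\hat\omega,\hat\nu)$.

Replace these four quantities by nearby constants $(\alpha',\kappa',\omega',\nu')$. Each summand then has mean zero in the scalar model (2.3) run with those constants. For the column sum in the first identity, this is Stein's unbiased risk formula. In the original coordinate $g$, the row law of that model has density
$$\varphi_{\alpha'^2/\alpha^2}(g-yu)\,(1-yu'),\qquad y=(\kappa'-\kappa)\omega/\alpha.$$
Its scores for $\alpha'^2/\alpha^2$ and $y$ are $(g^2-1)/2$ and $L_1$. Likewise, the column scores for $\omega'^2/\omega^2$ and $-(\nu'-\nu)\alpha/\omega$ are $(h^2-1)/2$ and $L_2$.

Set $\hat y_1=-\sqrt n(\hat\nu-\nu)\alpha/\omega$ and $\hat y_2=\sqrt n(\hat\kappa-\kappa)\omega/\alpha$. Let $\chi=(\chi_1,\chi_2)$ denote the summands at the true constants, and put $s_1=\mathrm E(L_1\chi_1)$ and $s_2=\tau\mathrm E(L_2\chi_2)$. Differentiating the mean-zero identities and using Taylor's theorem, we find that $\sqrt n$ times the estimation error equals
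$$Z_n(\chi)-\tfrac12\mathrm E\{(g^2-1)\chi_1\}Z_n(w^2)-\tfrac\tau2\mathrm E\{(h^2-1)\chi_2\}Z_n(u^2)-s_1\hat y_2-s_2\hat y_1+o_P(1),$$
where $Z_n$ is evaluated at the solution.

Linearizing $\hat\nu=1/(1+\hat\kappa)$ and $\hat\kappa\hat\nu=\hat\gamma$, and using (3.2), gives
$$\hat y_1-a_1\hat y_2=Z_n(u')+o_P(1),\qquad\hat y_2-a_2\hat y_1=Z_n(w')+o_P(1),$$
where $Z_n(u')=0$. Since $a_1a_2=\gamma<1$, the preceding expansion is $\mathbb Z_n(\psi)+o_P(1)$ for a $\psi$ with $\tilde\psi=\chi$. Its multipliers solve $\lambda_2-a_1\lambda_1=s_1$ and $\lambda_1-a_2\lambda_2=s_2$. By (2.10), the limiting variance is
$$\operatorname{Var}\chi_1+\tau\operatorname{Var}\chi_2+\frac{a_2s_1^2+2s_1s_2+a_1s_2^2}{1-\gamma}. \tag{A.15}$$

For $\hat\sigma^2$, up to constants, $\chi_1=\varsigma^2u^2$ and $\chi_2=-\varsigma^2h^2+2\varsigma\alpha L_2$. Integration by parts gives $s_2=-s_1=2\varsigma\alpha$, and
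$$\operatorname{Var}\chi_1=\mathrm E\epsilon^4-3\sigma^4+2\varsigma^4,\qquad\tau\operatorname{Var}\chi_2=(2\tau-4\gamma)\varsigma^4+4\varsigma^2\alpha^2.$$
Using $\alpha^2=\varsigma^2-\sigma^2$, (A.15) becomes
$$\mathrm E\epsilon^4-3\sigma^4+2(\tau-\gamma)\varsigma^4+\frac{2\sigma^4+2\{(1-\gamma)\varsigma^2-\sigma^2\}^2}{1-\gamma}>0.$$

For $\hat Q$, we have $\chi_1=0$, $\chi_2=2\varsigma\beta_*h+\varsigma^2h^2$ and $s_2=2\varsigma\tau\mathrm E\{w(\beta_*+\varsigma h)\}$. Then (A.15) becomes
$$4\varsigma^2Q+2\tau\varsigma^4+\frac{4\,[\tau\mathrm E\{\bar\beta(\beta_*+\varsigma h)\}-Q]^2}{1-\gamma}>0.$$

Theorem 1 implies the law of large numbers for square-integrable functions. In particular, $n^{-1}\sum_i\tilde r_i^4-3\hat\varsigma^4$ converges in probability to $\mathrm E\epsilon^4-3\sigma^4$. Hence $\hat\zeta_\sigma^2$ and $\hat\zeta_Q^2$ are consistent for these two variances, and Slutsky's theorem completes the proof. ∎

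**Proof of Corollary 2.** The substitution $b=\sqrt n\,\Sigma^{1/2}(\beta-\beta_0)$ puts the problem in the form (2.1). With $f=0$, we have $w=h/\sqrt\tau$, $a_2=1$ and $D=\mathcal D>0$. For $\psi_1=0$ and $\psi_2=w^2$, the solution of (2.9) is
$$\mu_1=B/D,\qquad\mu_2=\mu_1-1,\qquad\lambda_1=2A/D,\qquad\lambda_2=\lambda_1-2\mu_1/\sqrt\tau.$$
Substitute this in (2.10). Positivity follows from Theorem 1(c). ∎

**Proof of Corollary 3.** The functions $M_1$ and $M_2$ are Moreau-type envelopes, with $M_1'=-\alpha\omega u$ and $M_2'=-\alpha\omega w$. Take $\psi=(0,\ell(z,e),f(\bar\beta))/(\alpha\omega)$. Integration by parts shows that (2.9) is solved by
$$\mu_1=c_2/2,\qquad\mu_2=-c_1/2,\qquad\lambda_0=0,\qquad\lambda_1=0,\qquad\lambda_2=-1.$$
With these values, $\tilde\psi_1=M_1/(\alpha\omega)$ and $\tilde\psi_2=M_2/(\alpha\omega)+L_2$. Now use $\tau\mathrm E(L_2M_2)=-\alpha\omega$ and $\tau\mathrm EL_2^2=1+a_2$ in (2.10). ∎

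**Proof of Corollary 4.** After whitening, the coordinates orthogonal to $\beta_0$ are i.i.d. Gaussian and independent of $(t_i,Y_i)$. So A1 holds, with $p-1$ columns if $\beta_0\neq0$. The function $u$ is bounded and $u'<0$ everywhere, which gives the moments in A3 and also A4. Part (a) follows from Theorem 1.

For (b), $f=0$ gives $\tau\operatorname{Var}M_2=\alpha^2\omega^2/2$, so Corollary 3 yields the stated variance. Suppose that this variance were zero. By (A.14), $\ell(z,e)$ would be an affine combination of $uv$ and $\xi$. Since $\xi$ is nondegenerate given the other variables, its coefficient would vanish. Then $\ell(z,e)=c\,z\,\partial_z\ell(z,e)+c'$ for all $z$. Taking $z=0$ gives $c'=\log2$, while $ez\to\infty$ gives $c'=0$, a contradiction. ∎
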